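\documentclass[letterpaper,12pt]{article}
\usepackage[left=2cm,top=3cm,right=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{\textbf{Bounded and Unbounded Diameter Under Mean Curvature Flow in Higher Dimensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
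We show that a closed embedded mean curvature flow, of any dimension and codimension and in any Riemannian manifold, has bounded intrinsic diameter up to the first singular time unless some nonflat selfsimilar blowup limit splits off two lines. For hypersurfaces in $\R^{n+1}$ we can also allow Type I singularities modeled on any cylinder $S^{n-k}\times\R^k$. In particular, the bounded diameter conjecture holds for a dense set of mean convex initial data in every dimension. In the opposite direction, for every $n\geq3$ we construct a smooth metric on $\R^{n+1}$, arbitrarily $C^\infty$-close to the Euclidean one, in which a flow of mean convex spheres shrinks to a point while its intrinsic diameter tends to infinity. Thus the Riemannian form of the conjecture is false for all $n\geq 3$. For the exact Euclidean metric, the general case remains open.
\end{abstract}

\tableofcontents

\section{Introduction}

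Let $\{M_t\}_{t\in[0,T)}$ be a mean curvature flow of closed connected embedded hypersurfaces in $\R^{n+1}$, with first singular time $T$. The flow stays in a fixed ball and its area decreases. Neither fact controls the intrinsic distance $d_t$, because a thin part of $M_t$ can be very long and still have small area.

\begin{conjecture}[bounded diameter conjecture, {\cite[Conj.~1.1]{Du}}]\label{conj}
Every such flow satisfies
\begin{equation}\label{diam}
\sup_{t\in[0,T)}\diam(M_t,d_t)<\infty .
\end{equation}
\end{conjecture}

\noindent By Topping's inequality \cite{Top}, the bound \eqref{diam} would follow from
\begin{equation}\label{curv}
\sup_{t\in[0,T)}\int_{M_t}|A|^{n-1}\,d\mu<\infty .
\end{equation}
This stronger estimate fails for a thin rotationally symmetric $S^{n-2}\times S^2$. The results known so far all establish \eqref{curv}.

\begin{theorem}[earlier results]\label{known}
The bounds \eqref{diam} and \eqref{curv} hold in each of the following cases.
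\begin{enumerate}[(i)]
\item (Gianniotis--Haslhofer \cite{GH}) The flow is two-convex.
\item (Du \cite{Du}) Every singularity at time $T$ has a multiplicity one tangent flow which is either a neck $S^{n-1}\times\R$ or an asymptotically conical shrinker.
\item (Huang--Jiang \cite{HJ}) $n=2$.
\end{enumerate}
\end{theorem}

\noindent The last case uses the multiplicity one theorem of Bamler--Kleiner \cite{BK} and settles the conjecture in $\R^3$. For $n\geq3$ we know of no diameter bound that allows an unclassified noncompact shrinker, or a cylinder $S^{n-k}\times\R^k$ with $k\geq2$.

\subsection{Main results}

From now on, $\{M_t\}_{t\in[0,T)}$ is a mean curvature flow of closed connected embedded $n$-dimensional submanifolds, $n\geq2$, which stays in a compact subset of a Riemannian manifold $N$, and $T<\infty$. The codimension is arbitrary. We embed a neighborhood of this compact set isometrically in some $\R^L$, and take $L=n+1$ if $N=\R^{n+1}$.

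\begin{definition}[blowup shrinkers]\label{blowup}
A \emph{limit flow at $x_0$} is a limit, in the sense of Brakke flows, of
\[
r_i^{-1}\big(M_{t_i+r_i^2t}-x_i\big),\quad t<0,\qquad\text{where } (x_i,t_i)\to(x_0,T),\quad t_i\leq T,\quad r_i\to0 .
\]
It is a \emph{blowup shrinker} if it is nonzero and selfsimilar about the space-time origin. A blowup shrinker is \emph{flat} if it is a plane of multiplicity one. It \emph{splits off $k$ lines} if it is invariant under the translations in a $k$-dimensional subspace. We put
\[
Z=\{x_0:\ \text{some nonflat blowup shrinker at $x_0$ splits off two lines}\}.
\]
\end{definition}

\noindent For $N=\R^{n+1}$, we call $x_0$ a \emph{cylindrical singularity of index $k$} if some tangent flow at $(x_0,T)$ is a shrinking $S^{n-k}\times\R^k$ of multiplicity one. It is of \emph{Type I} if $(T-t)|A|^2$ is bounded in a space-time neighborhood of $(x_0,T)$.

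\begin{theorem}[diameter bound]\label{main}
Suppose that $Z=\emptyset$, or that $N=\R^{n+1}$ and every point of $Z$ is a cylindrical singularity of Type I. Then \eqref{diam} holds.
\end{theorem}

\noindent When $Z=\emptyset$, nothing is assumed about the smoothness, multiplicity, uniqueness or ends of the shrinkers that split off at most one line. Theorem \ref{main} covers situations in which \eqref{curv} is false. For \eqref{curv} we need a stronger assumption.

\begin{theorem}[curvature bound]\label{cb}
Suppose that, whenever a nonflat blowup shrinker is invariant along a line, its time $-1$ slice lies within bounded distance of that line. Then \eqref{curv} holds.
\end{theorem}

\noindent These theorems contain Theorem \ref{known}, as explained in Section \ref{completion}. They also give the following new cases, in which the assumptions concern only the initial data or the singular points themselves.

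\begin{corollary}\label{cor}
The bound \eqref{diam} holds in each of the following cases.
\begin{enumerate}[(i)]
\item $N=\R^{n+1}$, and every singularity at time $T$ is conical as in Theorem \ref{known}(ii), or cylindrical of index at most one, or cylindrical of Type I and arbitrary index.
\item $N=\R^{n+1}$, and $M_0$ belongs to a certain $C^2$-dense set of closed mean convex hypersurfaces.
\item $n=2$, $N$ is arbitrary, and all Gaussian densities at time $T$ are less than $2$. In this case \eqref{curv} holds as well.
\item $n=3$, $N$ is arbitrary, and all Gaussian densities at time $T$ are less than $\sqrt{2\pi/e}$, the entropy of $S^1$.
\item $n=4$, $\dim N=5$, and all Gaussian densities at time $T$ are less than $4/e$, the entropy of $S^2$.
\end{enumerate}
\end{corollary}

\noindent Our second main result shows that the assumption $Z=\emptyset$ cannot be removed in the Riemannian setting, even for mean convex flows.

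\begin{theorem}[unbounded diameter]\label{counter}
Let $n\geq3$ and $2\leq k\leq n-1$. There are smooth metrics $g$ on $\R^{n+1}$, arbitrarily $C^\infty$-close to the Euclidean metric and equal to it outside an arbitrarily small ball, and mean curvature flows $\{M_t\}_{t\in[0,T)}$ of embedded $n$-spheres in $(\R^{n+1},g)$, with the following properties.
\begin{enumerate}[(i)]
\item $H>0$, and the principal curvatures satisfy $\lambda_1+\dots+\lambda_{k+1}\geq cH$ for some $c>0$.
\item $M_t$ shrinks to the origin as $t\to T$. There $g$ is Euclidean to infinite order, and the tangent flow is $S^{n-k}\times\R^k$ with multiplicity one.
\item For all $t\in[0,T)$,
\[
\diam(M_t,d_t)\geq\frac13\log\frac1{T-t}.
\]
\end{enumerate}
\end{theorem}

\noindent So in the Riemannian setting the diameter bound fails for three-convex flows, and it fails for every round cylinder with more than one flat direction. The singularities in Theorem \ref{counter} are of Type II.

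We neither prove nor disprove Conjecture \ref{conj} for the exact Euclidean metric when $n\geq3$. For mean convex flows, the remaining case is that of Type II cylindrical singularities of index at least two. Theorem \ref{counter} shows that a proof in that case must use a property of $\R^{n+1}$ which is lost under $C^\infty$-small changes of the metric.

\subsection{Ideas and key ingredients}

The proof of Theorem \ref{cb} covers $M_t$ by balls on which the flow is regular and bounds the sum of their radii. This is the strategy of Huang--Jiang \cite{HJ} in $\R^3$. It cannot give Theorem \ref{main}: near a shrinker $\Sigma\times\R$ with $\Sigma$ asymptotically conical, the sum diverges logarithmically. We therefore count only \emph{peaks}, that is, points where the regularity scale is almost maximal in a large intrinsic ball. Every point is intrinsically close to a peak. On a conical sheet one can increase the regularity scale by moving outwards, so the peaks lie near the axis, where they can be counted.

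For the counting we follow Naber--Valtorta \cite{NV}. The estimate of $\beta$-numbers by density drops, the discrete Reifenberg theorem and the induction on the density are their ideas. Quantitative cone splitting for mean curvature flow is due to Cheeger--Haslhofer--Naber \cite{CHN}; see \cite{FL,FWWZ,HJ} for parabolic versions of the Naber--Valtorta method. At Type I cylindrical singularities we control the tilt of the axis by the \L ojasiewicz inequality of Colding--Minicozzi, as in \cite{GH,Du}.

For Theorem \ref{counter}, the hypersurface is a thin tube over a domain in $\R^k$, closed off along the boundary of the domain by fast moving bowl solitons. This resembles the degenerate neckpinches of Angenent--Vel\'azquez \cite{AV}. We prescribe the domains to be ellipsoids twisted into longer and longer spirals, solve the arrival time equation to infinite order, and absorb the error in the metric. The idea of absorbing an infinitely small error in the ambient metric comes from Simon \cite{Sim}. Tsiamis \cite{Tsi} used it to prescribe the singular sets of noncompact mean convex flows. His flows are tubes over all of $\R^k$, whereas here the moving caps are what create the length.

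\subsection{Organization of the paper}
\begin{itemize}
\item Section \ref{pre} fixes notation and recalls standard results.
\item Section \ref{self} studies the regions where the flow is almost selfsimilar.
\item Section \ref{pack} proves the packing estimate for peaks.
\item Section \ref{typeI} treats Type I cylindrical singularities.
\item Section \ref{arrival} constructs an approximate arrival time with spiral level sets.
\item Section \ref{completion} completes the proofs.
\end{itemize}

\section{Preliminaries}\label{pre}

We write $B(x,r)$ for open balls in $\R^L$. Constants may depend on the flow, but never on the time slice. In $\R^L$ the flow has normal velocity $\vec H+\vec F$, where $|\vec F|\leq\kappa$ and $\vec F$ comes from the second fundamental form of $N$. For $t\in[T/2,T]$, $x\in\R^L$ and $0<\tau\leq T/4$, define on $M_{t-\tau}$
\[
\Phi_x(p)=(4\pi\tau)^{-n/2}e^{-|p-x|^2/4\tau},\qquad S_x(p)=\vec H+\frac{(p-x)^\perp}{2\tau},
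\]
and put
\[
\Theta_t(x,r)=e^{\kappa^2r^2/2}\int_{M_{t-r^2}}\Phi_x\,d\mu .
\]
We omit the index $t$ when the time is fixed. Huisken's computation \cite{Hui} gives $\partial_\tau\int\Phi_x=\int(|S_x|^2+\vec F\cdot S_x)\Phi_x$. Hence, for $r_1<r_2$,
\begin{equation}\label{mon}
\Theta(x,r_2)-\Theta(x,r_1)\geq\frac12\int_{r_1^2}^{r_2^2}\int_{M_{t-\tau}}|S_x|^2\Phi_x\,d\mu\,d\tau .
\end{equation}
In particular, there is a constant $\Lambda\geq2$ with $\Theta\leq\Lambda$, and the area ratios of $M_t$ are uniformly bounded. If $t<T$ and $p\in M_t$, then $\Theta(p,r)\geq1$.

\begin{theorem}[compactness and cone splitting, \cite{Ilm,W97,W05}]\label{compact}
Every sequence of rescalings as in Definition \ref{blowup} subconverges to an integral Brakke flow, and the rescaled functions $\Theta$ converge locally uniformly to its Gaussian density ratios $\Theta^\infty(x,r)$, centered at time $0$. If $\Theta^\infty(x,\cdot)$ is constant, the limit is selfsimilar about $(x,0)$. If it is selfsimilar about both $(x,0)$ and $(y,0)$, it is invariant under translations in the direction $y-x$.
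\end{theorem}

\noindent By a diagonal argument, a limit of limit flows at points converging to $x_0$ is a limit flow at $x_0$. In particular, this applies to the tangent flows of a limit flow.

\begin{theorem}[local regularity, \cite{W05}]\label{reg}
There are $\eps_*,c_*\in(0,\frac1{10})$ and $r_*\in(0,\sqrt T/2)$ with the following property. Let $t\in[T/2,T)$, $r\leq r_*$ and $\Theta_t(p,r)\leq1+\eps_*$. Then, for $t'\in[t-c_*^2r^2,t]$, the set $M_{t'}\cap B(p,c_*r)$ satisfies $|A|\leq(c_*r)^{-1}$ and lies on a single graphical sheet, so that $d_{t'}(q,q')\leq2|q-q'|$ for any two of its points.
\end{theorem}

\noindent It follows that every nonflat blowup shrinker has density at least $1+\eps_*$ at the origin. Therefore a limit of nonflat blowup shrinkers is nonflat, and \emph{the set $Z$ is compact}.

\begin{definition}[regularity scale and peaks]\label{peak}
For $t\in[T/2,T)$ and $p\in M_t$, let
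\[
s(p)=\sup\{r\leq r_*:\ \Theta_t(q,r)\leq1+\eps_*\ \text{for all } q\in B(p,r)\}.
\]
For $K\geq0$, we call $p$ a \emph{$K$-peak} if $s(p')<2s(p)$ for all $p'\in M_t$ with $d_t(p,p')\leq Ks(p)$.
\end{definition}

\noindent On each time slice, $s$ has a positive lower bound, since $M_t$ is smooth and embedded. Theorem \ref{reg} applies with $r=s(p)$. Every point is a $0$-peak.

\begin{lemma}[point selection]\label{select}
For every $p_0\in M_t$ there is a $K$-peak $p$ with $d_t(p_0,p)\leq Ks(p)$.
\end{lemma}

\begin{proof}
If $p_j$ is not a $K$-peak, choose $p_{j+1}$ with $s(p_{j+1})\geq2s(p_j)$ and $d_t(p_j,p_{j+1})\leq Ks(p_j)$. Since $s\leq r_*$, this stops at a peak $p=p_J$, and $\sum_{j<J}s(p_j)\leq s(p)$.
\end{proof}

\begin{theorem}[discrete Reifenberg theorem, {\cite[Thm.~3.4]{NV}}]\label{reif}
There are $\delta_R>0$ and $D\geq1$, depending only on $L$, with the following property. Let $B(x_j,r_j)$ be finitely many disjoint balls with $x_j\in B(w,r)$ and $r_j\leq r$. Put $\mathfrak m=\sum_jr_j\delta_{x_j}$ and
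\[
\beta(x,\sigma)^2=\sigma^{-3}\inf_{\text{lines }\ell}\int_{B(x,\sigma)}\dist(y,\ell)^2\,d\mathfrak m(y).
\]
If $\int_{B(a,b)}\int_0^b\beta(x,\sigma)^2\frac{d\sigma}\sigma\,d\mathfrak m(x)\leq\delta_Rb$ for all $B(a,b)\subset B(w,2r)$, then $\sum_jr_j\leq Dr$.
\end{theorem}

\section{Almost selfsimilar regions}\label{self}

In this section $X\subset\R^L\setminus Z$ is a fixed compact set, and all statements are uniform in $t\in[T/2,T)$. In the compactness arguments we shall have $\Theta_{t_i}(x_i,r_i)\geq1+\eps_*/2$ with $x_i\in X$ and $r_i\to0$. This forces $t_i\to T$, so the limits are limit flows at points of $X$. We write
\[
W(x,r)=\Theta(x,2r)-\Theta(x,r).
\]

\begin{lemma}[distance to a line]\label{line}
There are $\delta_0\in(0,\frac12)$ and $C_0<\infty$ with the following property. Suppose that $x\in X$, $r\leq\delta_0r_*$, and
\[
\Theta(x,\delta_0r)\geq1+\eps_*/2,\qquad\Theta(x,r/\delta_0)-\Theta(x,\delta_0r)\leq\delta_0 .
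\]
Then there is a line $\ell$ through $x$ such that, for all $y\in B(x,r)$,
\[
\dist(y,\ell)^2\leq C_0r^2\big(W(x,r)+W(y,r)\big).
\]
\end{lemma}

\begin{proof}
Consider the quadratic form
\[
Q(v)=r^{-n-2}\int_{r^2}^{4r^2}\int_{M_{t-\tau}\cap B(x,r/\delta_0)}|v^\perp|^2\,d\mu\,d\tau,\qquad v\in\R^L .
\]
We have $(y-x)^\perp=2\tau(S_x-S_y)$, and $\Phi_x,\Phi_y\geq c(\delta_0)r^{-n}$ on the domain of integration. So \eqref{mon} gives
\[
Q(y-x)\leq C(\delta_0)r^2\big(W(x,r)+W(y,r)\big).
\]
It remains to show that the second smallest eigenvalue of $Q$ is at least $\delta_0$, provided $\delta_0$ is small. We can then take $\ell$ in the direction of a first eigenvector.

Suppose that this fails along a sequence with $\delta_0\to0$. Rescale about $(x_i,t_i)$ by $r_i^{-1}$. A subsequence converges to a nonflat blowup shrinker $\{\mu_t\}$ at a point of $X$, and $Q_i\to0$ on two-planes $V_i$ converging to some $V$. Let $v_i\in V_i$ converge to $v\in V$, and let $\varphi\in C_c^\infty(\R^L)$. The first variation formula for $\varphi v_i$ gives
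\[
\int\partial_{v_i}\varphi\,d\mu^i_t=\int(\nabla\varphi-\varphi\vec H)\cdot v_i^\perp\,d\mu^i_t .
\]
By \eqref{mon}, $\vec H$ is locally bounded in $L^2(d\mu^i_t\,dt)$. Hence the right hand side tends to zero in $L^1(-4,-1)$, and $\int\partial_v\varphi\,d\mu_t=0$ for almost every $t\in(-4,-1)$. By selfsimilarity, the shrinker is invariant under $V$. This contradicts $X\cap Z=\emptyset$.
\end{proof}

\noindent The next lemma is the reason for working with peaks.

\begin{lemma}[peaks lie on the axis]\label{axis}
Given $G\geq10$ and $\gamma,\eta\in(0,1)$, there are $\delta>0$ and $K<\infty$ with the following property. Let $\rho\leq\delta r_*$, and let $q,q'\in X$ satisfy $10\rho\leq|q-q'|\leq G\rho$. Suppose that, for some $E$,
\[
\Theta(z,G\delta\rho)>\max\{E-\delta,1+\eps_*\}\quad\text{and}\quad\Theta(z,\rho/\delta)\leq E\qquad\text{for } z=q,q'.
\]
Then every $K$-peak $p\in M_t$ with $|p-q|\leq2\rho$ and $s(p)\leq2\rho$ satisfies
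\[
\Theta(p,\gamma\rho)\geq E-\eta .
\]
Under the assumption of Theorem \ref{cb}, one can take $K=0$.
\end{lemma}

\begin{proof}
Take counterexamples with $\delta_i\to0$ and $K_i\to\infty$, and rescale about $(q_i,t_i)$ by $\rho_i^{-1}$. Denote the rescaled flows by $M^i_t$. After passing to a subsequence, $E_i\to E$, $p_i\to p$, and the flows converge to a nonflat blowup shrinker $\mathcal S$ of density $E$. By Theorem \ref{compact}, $\mathcal S$ is invariant along the line $\ell$ through $0$ and $\lim q_i'$. If $p\in\ell$, then $\Theta^\infty(p,\cdot)\equiv E$, and the conclusion holds for large $i$. So $p\notin\ell$. Since $p_i\in M^i_0$, we have $\Theta^\infty(p,\sigma)\geq1$ for all $\sigma>0$.

Under the assumption of Theorem \ref{cb}, the time $t$ slice of $\mathcal S$ lies within distance $C\sqrt{-t}$ of $\ell$. Then $\Theta^\infty(p,\sigma)\to0$ as $\sigma\to0$. This is a contradiction, and the peak property has not been used.

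In the general case we use the scaling identity
\begin{equation}\label{scal}
\Theta^\infty(\lambda z,\lambda\sigma)=\Theta^\infty(z,\sigma),\qquad\lambda>0 .
\end{equation}
A tangent flow of $\mathcal S$ at $(p,0)$ is invariant along $\ell$. By \eqref{scal}, it is selfsimilar about $(ap,0)$ for every $a\in\R$, so it is also invariant along $\R p$. It is a blowup shrinker at a point of $X$, hence flat. Thus $\Theta^\infty(p,0^+)=1$.

By continuity and monotonicity, there is $c>0$ such that $\Theta^\infty(\cdot,c)<1+\eps_*$ on $\overline B(p,2c)$. By \eqref{scal}, $\Theta^\infty(\cdot,\lambda c)<1+\eps_*$ on $\overline B(\lambda p,2\lambda c)$ for all $\lambda>0$. Consequently, if points of $M^i_0$ converge to $\lambda p$, their regularity scales are eventually at least $\lambda c$. In particular, $s(p_i)\geq c$ for large $i$.

Fix $\lambda\geq1$ with $\lambda c\geq4$. Choose points $p=z_0,z_1,\dots,z_J=\lambda p$ in order along the segment from $p$ to $\lambda p$, with spacing less than $c_*c/2$. For large $i$, Theorem \ref{reg} applies to $M^i$ at each $z_j$ with radius $c$. Since $\Theta^\infty(z_j,\sigma)\geq1$ for all $\sigma$, the area bounds show that $M^i_{-\sigma^2}$ meets $B(z_j,C\sigma)$ for large $i$. The speed of $M^i$ near $(z_j,0)$ is bounded, and $\sigma$ is arbitrary. So there are $p_{i,j}\in M^i_0$ with $p_{i,j}\to z_j$, where we take $p_{i,0}=p_i$.

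By Theorem \ref{reg}, the intrinsic distance from $p_i$ to $p_{i,J}$ is at most $2\sum_j|p_{i,j+1}-p_{i,j}|$, which is bounded. For large $i$ it is therefore less than $K_is(p_i)$. But $s(p_{i,J})\geq4\geq2s(p_i)$, so $p_i$ is not a $K_i$-peak. This contradiction proves the lemma.
\end{proof}

\section{Packing of peaks}\label{pack}

We first count balls whose centers have almost constant density.

\begin{proposition}[packing of pinched points]\label{pinched}
Let $X\subset\R^L\setminus Z$ be compact. There are $\eta\in(0,\eps_*/2]$ and $\Gamma\geq4$ with the following property. Let $B(x_j,r_j)$ be finitely many disjoint balls with $x_j\in X\cap B(w,r)$ and $r_j\leq r\leq r_*/\Gamma$. If
\[
\Theta(x_j,r_j/\Gamma)\geq1+\eps_*/2,\qquad\Theta(x_j,\Gamma r)-\Theta(x_j,r_j/\Gamma)\leq\eta
\]
for all $j$, then $\sum_jr_j\leq Dr$.
\end{proposition}

\begin{proof}
Let $\Gamma=4/\delta_0$ and $\eta\leq\delta_0$. We argue by induction on the number of balls, the case of one ball being trivial. The hypotheses pass to subfamilies and to smaller values of $r$. Removing one ball and applying the inductive hypothesis, we obtain
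\begin{equation}\label{upper}
\sum\{r_j:\ x_j\in B(a,b),\ r_j\leq b\}\leq(D+1)b\qquad\text{for every ball } B(a,b).
\end{equation}
Here the inductive hypothesis is applied to $B(a,b)$ if $b\leq r$, and to $B(w,r)$ otherwise.

Let $\sigma\leq2r$. If $B(x_j,\sigma)$ contains no other center, then $\beta(x_j,\sigma)=0$. If it contains $x_l\neq x_j$, then $r_j,r_l\leq\sigma$ by disjointness, and Lemma \ref{line} applies at $x_j$ with radius $\sigma$. In both cases,
\[
\beta(x_j,\sigma)^2\leq\frac{C_0}\sigma\sum_{0<|x_l-x_j|<\sigma}r_l\big(W(x_j,\sigma)+W(x_l,\sigma)\big).
\]
Let $B(a,b)\subset B(w,2r)$. Multiply by $r_j$, sum over $x_j\in B(a,b)$, and use the symmetry in $j,l$ together with \eqref{upper}. This gives
\[
\int_{B(a,b)}\int_0^b\beta^2\,\frac{d\sigma}\sigma\,d\mathfrak m
\leq2C_0(D+1)\sum_{\substack{x_j\in B(a,2b)\\ r_j\leq b}}r_j\int_{r_j}^bW(x_j,\sigma)\frac{d\sigma}\sigma .
\]
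The last integral is at most $\Theta(x_j,2b)-\Theta(x_j,r_j)\leq\eta$. By \eqref{upper}, the right hand side is at most $4C_0(D+1)^2\eta b$. For $\eta$ small, Theorem \ref{reif} completes the induction.
\end{proof}

\begin{theorem}[packing of peaks]\label{packing}
Let $X\subset\R^L\setminus Z$ be compact. There are $K,C<\infty$ with the following property. If $t\in[T/2,T)$ and $P\subset M_t\cap X$ is a set of $K$-peaks such that the balls $B(p,c_*s(p)/4)$ are disjoint, then
\[
\sum_{p\in P}s(p)\leq C .
\]
Under the assumption of Theorem \ref{cb}, one can take $K=0$.
\end{theorem}

\begin{proof}
The set $P$ is finite. Choose $R_0\leq r_*$ such that the closed $2R_0$-neighborhood $X'$ of $X$ misses $Z$. Let $\eta,\Gamma$ be given by Proposition \ref{pinched} for $X'$, and put $G=40D$. Let $\delta,K$ be given by Lemma \ref{axis} for $X'$, $G$, $\eta$ and $\gamma=1/(20\Gamma)$. We may assume that $\delta\leq\min\{\eta,1/\Gamma\}$. Define
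\[
m(z,R)=\sum\{s(p):\ p\in P\cap B(z,R),\ s(p)\leq R\}.
\]
By disjointness, for each $\theta>0$,
\begin{equation}\label{count}
\#\{p\in P\cap B(z,R):\ s(p)\geq\theta R\}\leq C(\theta).
\end{equation}
Call $(z,R)$ \emph{$E$-admissible} if $z\in X$, $R\leq R_0$, and $\Theta(\cdot,R)\leq E$ on $B(z,2R)$.

\medskip\noindent\textbf{Claim.} For each $E\geq1+\eps_*$ there is $C_E$, independent of $t$ and $P$, such that $m(z,R)\leq C_ER$ whenever $(z,R)$ is $E$-admissible.

\medskip
Every pair $(z,R_0)$ with $z\in X$ is $\Lambda$-admissible. So the claim and \eqref{count} imply the theorem.

If $E=1+\eps_*$, then $s\geq R$ on $M_t\cap B(z,R)$, and the claim follows from \eqref{count}. It therefore suffices to deduce the claim for $E>1+\eps_*$ from the claim for
\[
E'=\max\{E-\delta,1+\eps_*\}.
\]
Let $(z,R)$ be $E$-admissible, and put $R'=\delta R/(G\Gamma)$. By \eqref{count} and a covering by boundedly many balls, it is enough to prove $m(z',R')\leq CR'$ for $z'\in P\cap B(z,R)$.

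\medskip\noindent\emph{Step 1: stopping radii.} For $0<r\leq GR'$ define
\[
F_r=\{q\in B(z,2R):\ \Theta(q,\delta r)>E'\}.
\]
These sets increase with $r$. For each $p$ that contributes to $m(z',R')$, let
\[
\rho(p)=\inf\{r\in(0,R']:\ F_r\cap B(p,r)\neq\emptyset\},
\]
with $\rho(p)=R'$ if there is no such $r$. Since $E'\geq1+\eps_*$, we have $s(p)\leq\rho(p)$.

Selecting greedily in order of decreasing $\rho$, we find points $p_j$, with $\rho_j=\rho(p_j)$, such that the balls $B(p_j,\rho_j/20)$ are disjoint and each $p$ is assigned to some $j$ with $\rho(p)\leq\rho_j$ and $|p-p_j|<\rho_j/10$. By the definition of $\rho_j$, we have $\Theta(\cdot,\delta\rho_j/2)\leq E'$ on $B(p_j,\rho_j/2)$. Hence $P\cap B(p_j,\rho_j/10)$ is covered by boundedly many balls $B(z'',\delta\rho_j/2)$ for which $(z'',\delta\rho_j/2)$ is $E'$-admissible. Using \eqref{count} once more, we get
\[
m(z',R')\leq C(1+C_{E'})\sum_j\rho_j .
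\]
It remains to show that $\sum_j\rho_j\leq CR'$.

The number of $j$ with $\rho_j\geq R'/2$ is bounded, so we discard them. For every other $j$ choose $q_j\in F_{2\rho_j}\cap B(p_j,2\rho_j)$. Call $j$ \emph{axial} if there is $q'\in F_{G\rho_j}$ with $10\rho_j\leq|q'-q_j|\leq G\rho_j$. Otherwise call $j$ \emph{isolated}.

\medskip\noindent\emph{Step 2: axial indices.} If $j$ is axial, Lemma \ref{axis} gives
\[
\Theta\big(p_j,\rho_j/(20\Gamma)\big)\geq E-\eta\geq1+\eps_*/2 .
\]
Also $\Theta(p_j,\Gamma R')\leq E$. Proposition \ref{pinched}, applied to the balls $B(p_j,\rho_j/20)$, shows that the sum of $\rho_j$ over the axial indices is at most $20DR'$.

\medskip\noindent\emph{Step 3: isolated indices.} For $w\in\R^L$ and $0<r\leq GR'$, let $I(w,r)$ be the set of isolated $j$ with $q_j\in B(w,r)$ and $\rho_j\leq r/G$. Put
\[
\Xi=\sup_{w,r}\ \frac1r\sum_{j\in I(w,r)}\rho_j .
\]
This is finite, since there are finitely many indices.

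Fix $w$ and $r$. Select greedily $I_0\subset I(w,r)$ such that the balls $B(q_i,G\rho_i/2)$, $i\in I_0$, are disjoint, and each $j\in I(w,r)$ is assigned to some $i\in I_0$ with $\rho_j\leq\rho_i$ and $|q_j-q_i|<G\rho_i$. We have
\[
E'<\Theta(q_i,2\delta\rho_i)\leq\Theta\big(q_i,G\rho_i/(2\Gamma)\big)\leq\Theta(q_i,\Gamma r)\leq E .
\]
So Proposition \ref{pinched} applies to these balls and gives $\sum_{i\in I_0}\rho_i\leq2Dr/G=r/20$.

If $j$ is assigned to $i$, then $q_j\in F_{2\rho_j}\subset F_{G\rho_i}$. Since $i$ is isolated, it follows that $|q_j-q_i|<10\rho_i$. The indices assigned to $i$ with $\rho_j\leq10\rho_i/G$ thus belong to $I(q_i,10\rho_i)$, and they contribute at most $10\,\Xi\rho_i$. The other indices assigned to $i$ satisfy $10\rho_i/G<\rho_j\leq\rho_i$ and $p_j\in B(q_i,12\rho_i)$. Their number is bounded by a constant $C(G)$, since the balls $B(p_j,\rho_j/20)$ are disjoint. Altogether,
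\[
\Xi\leq\tfrac1{20}\big(10\,\Xi+C(G)\big),
\]
so $\Xi\leq C(G)$. Every isolated index belongs to $I(z',GR')$. Hence the sum of $\rho_j$ over the isolated indices is at most $C(G)GR'$. This proves the claim and the theorem.
\end{proof}

\section{Neighborhoods of Type I cylindrical singularities}\label{typeI}

In this section $N=\R^{n+1}$. We use three results from the literature.

\begin{theorem}\label{cited}
\begin{enumerate}[(i)]
\item (Bamler--Lai \cite[Thm.~1.12]{BL}) Every nonzero limit flow at a cylindrical singularity of index $k\geq1$ is either a plane of multiplicity one, or a convex ancient flow which is asymptotic as $t\to-\infty$ to a round cylinder of index at most $k$.
\item (Lynch \cite{Lyn}) A convex ancient flow with $|A|^2\leq C/(-t)$ is a plane, a round shrinking sphere or a round shrinking cylinder.
\item (Colding--Minicozzi \cite{CM15,CM25}) Let $\{\Sigma^i_\tau\}_{\tau\in[0,\tau_i]}$, $\tau_i\geq2$, be renormalized flows with uniformly bounded entropy. Suppose that, on the time interval $[0,2]$, they converge locally smoothly to $\mathcal C=S^{n-k}_{\sqrt{2(n-k)}}\times\R^k$, and that $\Sigma^i_{\tau_i}$ converges locally smoothly to a rotation $\mathcal C'$ of $\mathcal C$. Then $\mathcal C'=\mathcal C$. Moreover, cylindrical tangent flows are unique.
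\end{enumerate}
\end{theorem}

\begin{proposition}\label{tube}
Let $x_0$ be a cylindrical singularity of Type I and index $k\geq1$. There is $r>0$ such that $d_t(p,p')\leq1$ for all $t\in[T-r^2,T)$ and all $p,p'\in M_t\cap B(x_0,r)$.
\end{proposition}

\begin{proof}
Assume that $x_0=0$, and let $V$ be the axis of the tangent flow. By the Type I bound, a normal trajectory near the origin moves a distance at most $C_1r$ during the time interval $[T-r^2,T)$.

\medskip\noindent\emph{Step 1: every nearby point lies on a neck.} Let $p_i\in M_{t_i}$ with $(p_i,t_i)\to(0,T)$. Since the density at $(0,T)$ exceeds $1+\eps_*$, we have $s(p_i)\to0$. Rescale about $(p_i,t_i)$ by $s(p_i)^{-1}$. By the definition of $s$, no subsequential limit is a plane of multiplicity one. Every limit satisfies $|A|^2\leq C/(-t)$. By Theorem \ref{cited}(i),(ii), it is a round shrinking sphere or cylinder, say of index $j$. Theorem \ref{reg} bounds its curvature near the origin up to time $0$. So it becomes extinct at a positive time, and the convergence is smooth up to time $0$.

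Thus, near $(0,T)$, each point of the flow has a well defined index $j$, namely the number of principal curvatures that are small compared with $|A|$. This index is locally constant. Given $(p,t)$, put $\sigma=\max\{|p|,\sqrt{T-t}\}$ and follow the normal trajectory of $p$ back to time $T-\sigma^2$. It stays in $\overline B(0,(C_1+1)\sigma)$ and ends in a region where the flow is close to its tangent flow. Hence $j=k$.

\medskip\noindent\emph{Step 2: the axes are close to $V$.} For a convergent sequence as in Step 1, let $(x_i,T_i)$ be the point closest to $p_i$ on the extinction set of the approximating cylinder. Then $(x_i,T_i)\to(0,T)$. Choose $\sigma_i\to0$ with
\[
\sigma_i\gg|x_i|+|T_i-T|^{1/2}+s(p_i).
\]
Consider the renormalized flow centered at $(x_i,T_i)$, between the times $T_i-\sigma_i^2$ and $t_i$. Initially it is close to the cylinder with axis $V$, and at the end it is close to the approximating cylinder at $p_i$. By Theorem \ref{cited}(iii), the axes of the latter converge to $V$.

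Consequently, in a sufficiently small space-time neighborhood $U$ of $(0,T)$, the following hold at every $p\in M_t$:
\begin{enumerate}[(a)]
\item $|\langle\nu(p),v\rangle|\leq|v|/10$ for all $v\in V$;
\item the component of $M_t\cap(p+V^\perp)$ through $p$ is a sphere of intrinsic diameter at most $1/2$.
\end{enumerate}

\noindent\emph{Step 3: connecting paths.} Fix $R>C_1+2\sqrt n+3$. Choose $r<1/8$ so small that $B(0,10Rr)\times[T-r^2,T)\subset U$, and that $M_{T-r^2}$ is very close to the tangent flow in $B(0,10Rr)$. For $t\geq T-r^2$, the set $M_t\cap B(0,5Rr)$ lies within distance $(C_1+2\sqrt n)r$ of $V$. So it misses $V^\perp\cap\partial B(0,Rr)$. By (a), the sets $M_t\cap V^\perp\cap B(0,Rr)$ are transverse intersections, and hence they move by an isotopy. They are connected at time $T-r^2$, and therefore at all later times. By (b), they have intrinsic diameter at most $1/2$.

Let $\pi$ be the orthogonal projection onto $V$. By (a), $\pi|_{M_t}$ is a submersion in $U$, and horizontal lifting increases lengths by a factor of at most $2$. For $p\in M_t\cap B(0,r)$, lift the segment from $\pi(p)$ to $0$. This gives a path in $M_t$ of length at most $2r$ from $p$ to $M_t\cap V^\perp\cap B(0,3r)$. Hence $d_t(p,p')\leq4r+1/2\leq1$.
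\end{proof}

\section{An arrival time with spiral level sets}\label{arrival}

This section is independent of the previous ones. Fix $2\leq k\leq n-1$, put $m=n-k$, and write $(x,y)\in\R^k\times\R^{m+1}$. A function of $(x,y)$ is \emph{radial} if it depends only on $x$ and $|y|$. The level sets of a function $u$ move by Euclidean mean curvature flow if $\cN[u]=0$, where
\[
\cN[u]=\cF(\nabla u,\nabla^2u),\qquad\cF(p,X)=1+\operatorname{tr}X-\frac{X(p,p)}{|p|^2}.
\]
We shall solve this equation to infinite order along $\{x=0\}$, with $u(x,0)$ prescribed.

\subsection{The spiral and the function classes}

Let $\xi(\omega)=(\cos\omega,\sin\omega,0,\dots,0)\in\R^k$. For $x\neq0$ define
\begin{equation}\label{spiral}
d(x)=\Big(4|x|^2-3\big\langle x,\xi(|x|^{-2})\big\rangle^2\Big)^{1/2},\qquad f=e^{-1/d},\qquad\eps=|\nabla f|,
\end{equation}
and put $d(0)=f(0)=\eps(0)=0$. Then $|x|\leq d\leq2|x|$. Moreover $d=d_0\circ\zeta$, where $d_0(x)^2=x_1^2+4\sum_{i\geq2}x_i^2$ and $\zeta$ rotates $x$ by the angle $-|x|^{-2}$ in the $(x_1,x_2)$-plane. Since $|\nabla d_0|\geq1$ and $|D\zeta^{-1}|\leq1+2|x|^{-2}$, we have $|\nabla d|\geq|x|^2/3$ for $|x|\leq1$.

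Since $\eps=f|\nabla d|/d^2$, it follows that $f/\eps$, $\eps/f$, $\log\eps$ and all their derivatives are bounded near $0$ by negative powers of $|x|$. On the other hand, every negative power of $|x|$ is bounded by $C\eps^{-\theta}$, for each $\theta>0$.

Put
\[
\varrho=(\eps^2+|y|^2)^{1/2},\qquad\Omega_c=\{0<|x|<c,\ |y|<1/2\}.
\]
We always take $c$ so small that $\varrho\leq1$ on $\Omega_c$.

\begin{definition}[function classes]
A smooth function $\varphi$ belongs to $\cO(\eps^a\varrho^b)$ if, on some $\Omega_c$,
\[
|\partial_x^\alpha\partial_y^\beta\varphi|\leq C_{\alpha,\beta,\theta}\,\eps^{a-\theta}\varrho^{b-|\beta|}\qquad\text{for all }\alpha,\beta\text{ and all }\theta>0 .
\]
\end{definition}

\noindent Thus $f,\eps\in\cO(\eps)$. Weights multiply under products, $\partial_x$ preserves the weight, and $\partial_y$ divides it by $\varrho$. Since $\eps\leq\varrho\leq1$, replacing a factor $\eps$ by $\varrho$, or dropping a factor $\varrho$, enlarges the class. If $\varphi\in\cO(\varrho^2)$ and $\varphi\geq c\varrho^2$, then $1/\varphi\in\cO(\varrho^{-2})$.

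We also use the variable $Y=y/\eps$, for which $\varrho=\eps\langle Y\rangle$ with $\langle Y\rangle=(1+|Y|^2)^{1/2}$. We have $\partial_x|_Y=\partial_x|_y+(\partial_x\log\eps)\,y\cdot\partial_y$. Hence, in the variables $(x,Y)$, the definition reads
\begin{equation}\label{Yclass}
|\partial_x^\alpha\partial_Y^\beta\varphi|\leq C_{\alpha,\beta,\theta}\,\eps^{a+b-\theta}\langle Y\rangle^{b-|\beta|}.
\end{equation}

\subsection{The bowl soliton and its linearization}

\begin{lemma}[ODE estimate]\label{ode}
Suppose that $z'+qz=h$ on $[r_1,R)$, where $r_1\geq1$, $q\geq cr$ and $|h|\leq C_hr^a$. Then
\[
|z|\leq C\big(C_h+|z(r_1)|\big)r^{a-1},
\]
with $C$ independent of $R$. If in addition $q^{(l)}=O(r^{1-l})$ and $h^{(l)}=O(r^{a-l})$ for all $l$, then $z^{(l)}=O(r^{a-1-l})$ for all $l$. For fixed $q$, the constants depend linearly on $|z(r_1)|$ and on finitely many of the bounds for $h$.
\end{lemma}

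\begin{proof}
For large $r$ we have $(r^{a-1})'+qr^{a-1}\geq cr^a/2$, so comparison applies there. On the remaining bounded interval, $|z|\leq|z(r_1)|+\int|h|$. For the derivatives, use induction and
\[
(z^{(l)})'+qz^{(l)}=h^{(l)}-\sum_{i=1}^l\binom liq^{(i)}z^{(l-i)}=O(r^{a-l}).\qedhere
\]
\end{proof}

\noindent Let $B(Y)=b(|Y|)$ be the bowl soliton over $\R^{m+1}$ \cite{AW,CSS}. It is smooth, $D^2B>0$, and
\begin{equation}\label{bowl}
\frac{b''}{1+b'^2}+\frac{mb'}r=1,\qquad b(0)=b'(0)=0,\qquad\lim_{r\to\infty}\frac{b'(r)}r=\frac1m .
\end{equation}
The function $w=b'-r/m$ solves $w'+qw=-1/m$ with $q=m(1+b'^2)/r$. So $w=O(r^{-1})$ by Lemma \ref{ode}. Now differentiate this equation $l$ times. The term $q^{(l)}w$ contains $w^{(l)}$ with the coefficient $2mb'w/r=O(r^{-1})$, which we absorb into $q$. By induction, the other terms are $O(r^{-l})$. Thus
\begin{equation}\label{bowlasy}
w^{(l)}=O(r^{-1-l})\qquad\text{for all } l\geq0 .
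\end{equation}
In particular, $cI\leq D^2B\leq CI$ on $\R^{m+1}$.

Our first approximation is
\[
u_0(x,y)=-f(x)-\eps^2B(y/\eps).
\]
By \eqref{bowlasy}, \eqref{Yclass} and $\log\langle Y\rangle\leq C\eps^{-\theta}$,
\begin{equation}\label{u0}
u_0+f+\frac{|y|^2}{2m}\in\cO(\eps^2).
\end{equation}
Put $p_0=(-\nabla f,\nabla_yu_0)$ and $X_0=\operatorname{diag}(0,\nabla_y^2u_0)$. Then $p_0\in\cO(\varrho)$, $X_0\in\cO(1)$, and $|p_0|^2=\eps^2(1+b'^2)\geq c\varrho^2$. Equation \eqref{bowl} says exactly that
\[
\cF(p_0,X_0)=0 .
\]
Let $\cL$ be the part of the linearization of $\cF$ at $(p_0,X_0)$ that contains only $y$-derivatives. If $\varphi=\eps^2\Psi(x,Y)$, then $\cL\varphi$ is obtained by applying to $\Psi$ an elliptic operator in $Y$, with smooth coefficients independent of $x$ and with no term of order zero. For radial $\Psi$, with $r=|Y|$,
\begin{equation}\label{L}
\cL\varphi=\frac{\Psi''}{1+b'^2}+\frac{m\Psi'}r-\frac{2b'b''\Psi'}{(1+b'^2)^2}.
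\end{equation}

\begin{lemma}[linear problem]\label{linear}
Let $j\geq0$, and let $h\in\cO(\eps\varrho^j)$ be radial. There is a radial $\varphi\in\cO(\eps\varrho^{j+2})$ with $\cL\varphi=h$ and $\varphi(x,0)=0$.
\end{lemma}

\begin{proof}
By \eqref{L}, the equation for $z=\Psi'$ is
\[
z'+qz=(1+b'^2)h,\qquad q=\frac{m(1+b'^2)}r-\frac{2b'b''}{1+b'^2}.
\]
By \eqref{bowlasy}, $q$ satisfies the assumptions of Lemma \ref{ode} for $r\geq r_1$, if $r_1$ is large.

For fixed $x$, solve the Dirichlet problem with zero boundary values on $\{|Y|\leq r_1+1\}$. The solution is radial by uniqueness, and it satisfies Schauder estimates. Subtract its value at $Y=0$, and continue it outwards by the ODE. By \eqref{Yclass} and Lemma \ref{ode} with $a=j+2$, we obtain
\[
|\partial_Y^\beta\Psi|\leq C\eps^{1+j-\theta}\langle Y\rangle^{j+2-|\beta|}.
\]
This construction is linear and independent of $x$, so it commutes with $\partial_x|_Y$. Hence $\partial_x^\alpha\Psi$ satisfies the same bounds. By \eqref{Yclass}, $\varphi=\eps^2\Psi\in\cO(\eps\varrho^{j+2})$.
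\end{proof}

\subsection{Solving to infinite order}

\begin{lemma}[error estimate]\label{error}
Let $v\in u_0+\cO(\eps\varrho^2)$. Then
\begin{equation}\label{close}
\nabla v-p_0\in\cO(\eps\varrho),\qquad\nabla^2v-X_0\in\cO(\eps),\qquad\cN[v]\in\cO(\eps),
\end{equation}
and $|\nabla v|\geq c\varrho$ for small $|x|$. If $\varphi\in\cO(\eps\varrho^{j+2})$ with $j\geq0$, then $\cL\varphi\in\cO(\eps\varrho^j)$ and
\[
\cN[v+\varphi]-\cN[v]-\cL\varphi\in\cO(\eps\varrho^{j+1}).
\]
\end{lemma}

\begin{proof}
The first two statements of \eqref{close} follow from \eqref{u0}. In particular, for small $|x|$ we have $|p|\geq c\varrho$ on the segment from $p_0$ to $\nabla v$. The function $\cF$ is affine in $X$, and it is rational and homogeneous of degree zero in $p$, with denominator $|p|^2$. Hence $\cF_X\in\cO(1)$ and $\cF_p\in\cO(\varrho^{-1})$ along the segment from $(p_0,X_0)$ to $(\nabla v,\nabla^2v)$. Integrating along this segment gives $\cN[v]\in\cO(\eps)$. In the same way,
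\[
\cF_X(\nabla v,\nabla^2v)-\cF_X(p_0,X_0)\in\cO(\eps),\qquad
\cF_p(\nabla v,\nabla^2v)-\cF_p(p_0,X_0)\in\cO(\eps\varrho^{-1}).
\]
These estimates hold uniformly with $v$ replaced by $v+\sigma\varphi$, $\sigma\in[0,1]$. Since $\nabla^2\varphi\in\cO(\eps\varrho^j)$ and $\nabla\varphi\in\cO(\eps\varrho^{j+1})$, we get
\[
\cN[v+\varphi]-\cN[v]-\cF_X(p_0,X_0)\cdot\nabla^2\varphi-\cF_p(p_0,X_0)\cdot\nabla\varphi\in\cO(\eps^2\varrho^j)\subset\cO(\eps\varrho^{j+1}).
\]
The terms of the linearization that are not part of $\cL$ involve $\nabla_x^2\varphi$ and $\nabla_x\nabla_y\varphi$ with coefficients in $\cO(1)$, and $\nabla_x\varphi$ with a coefficient in $\cO(\varrho^{-1})$. All of them lie in $\cO(\eps\varrho^{j+1})$. The terms of $\cL\varphi$ lie in $\cO(\eps\varrho^j)$.
\end{proof}

\begin{proposition}[approximate arrival time]\label{approx}
There is a radial function $u\in u_0+\cO(\eps\varrho^2)$ with $u(x,0)=-f(x)$ and $\cN[u]\in\cO(\eps\varrho^j)$ for every $j\geq0$.
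\end{proposition}

\begin{proof}
We have $\cN[u_0]\in\cO(\eps)$. Suppose that $u_j\in u_0+\cO(\eps\varrho^2)$ is radial and $\cN[u_j]\in\cO(\eps\varrho^j)$. Use Lemma \ref{linear} to solve $\cL\varphi_j=-\cN[u_j]$, and put $u_{j+1}=u_j+\varphi_j$. Then $\cN[u_{j+1}]\in\cO(\eps\varrho^{j+1})$ by Lemma \ref{error}.

We sum the corrections as in Borel's lemma. Let $\chi$ be a smooth cutoff function, supported in the unit ball and equal to $1$ on the ball of radius $1/2$. The bounds $|\partial_x^\alpha[\chi(x/a)]|\leq C_\alpha|x|^{-|\alpha|}$ are uniform in $a$, and $\eps\to0$ as $x\to0$. So we can choose $a_j\to0$ such that $\tilde\varphi_j=\chi(x/a_j)\varphi_j$ is defined for all $x\neq0$ and
\[
|\partial_x^\alpha\partial_y^\beta\tilde\varphi_j|\leq2^{-j}\eps^{1-1/(j+1)}\varrho^{j+2-|\beta|}\qquad\text{for }|\alpha|+|\beta|\leq j .
\]
Put $u=u_0+\sum_j\tilde\varphi_j$. The sum is locally finite on $\{x\neq0\}$, and $\sum_{l\geq j}\tilde\varphi_l\in\cO(\eps\varrho^{j+2})$ for each $j$. For small $|x|$ this tail equals $u-u_j$. By Lemma \ref{error}, $\cN[u]-\cN[u_j]\in\cO(\eps\varrho^j)$.
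\end{proof}

\section{Completion of the proofs}\label{completion}

\begin{proof}[Proof of Theorem \ref{main}]
Since $Z$ is compact, Proposition \ref{tube} gives finitely many open balls $U_1,\dots,U_J$ covering $Z$, and a time $t_1\in[T/2,T)$, such that each $M_t\cap U_l$ has $d_t$-diameter at most $1$ for $t\geq t_1$. If $Z=\emptyset$, take $J=0$. Let $X$ be the complement of $\bigcup_lU_l$ in a compact set containing the flow, and let $K$ be given by Theorem \ref{packing}.

Fix $t\geq t_1$. By the Vitali covering argument, there is a set $P$ of $K$-peaks in $M_t\cap X$ such that the balls $B(p,c_*s(p)/4)$ are disjoint, and such that for every $K$-peak $p'\in M_t\cap X$ there is $p\in P$ with
\begin{equation}\label{vitali}
s(p')\leq2s(p),\qquad|p-p'|<c_*s(p).
\end{equation}
By Theorem \ref{reg}, $d_t(p,p')\leq s(p)$. By Lemma \ref{select}, $M_t$ is therefore covered by the closed intrinsic balls of radius $(2K+1)s(p)$ about the points $p\in P$, together with at most $J$ closed intrinsic balls of radius $Kr_*+1$. Since $M_t$ is connected,
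\[
\diam(M_t,d_t)\leq2(2K+1)\sum_{p\in P}s(p)+2J(Kr_*+1)\leq C .
\]
On $[0,t_1]$ the diameter is bounded by smoothness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cb}]
The assumption implies that $Z=\emptyset$. Apply Theorem \ref{packing} with $K=0$, and choose $P$ as above. By \eqref{vitali}, the balls $B(p,c_*s(p))$ cover $M_t$. In each of them, $|A|\leq C/s(p)$ and the area of $M_t$ is at most $Cs(p)^n$. Hence $\int_{M_t}|A|^{n-1}\,d\mu\leq C\sum_{p\in P}s(p)\leq C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) At a neck singularity, Theorem \ref{cited}(i) shows that the nonflat blowup shrinkers are round spheres or necks. At a spherical singularity the flow becomes round, and they are spheres.

At a conical singularity, the tangent flow is unique by Chodosh--Schulze \cite{CS}, and it is regular at every point of $\{t\leq0\}$ other than the space-time origin. Compare the scale $r_i$ with the parabolic distance from $(x_i,t_i)$ to $(x_0,T)$. If the distance is $O(r_i)$, the limit flow is a space-time translate of the tangent flow. If it is much larger than $r_i$, the limit flow is a plane of multiplicity one or is empty, by Theorem \ref{reg}. A nonflat asymptotically conical shrinker does not split off a line, because its asymptotic cone is smooth away from the origin.

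So none of these points lies in $Z$, and Theorem \ref{main} applies.

(ii) By Daniels-Holgate--Hershkovits--Sz\'ekelyhidi \cite{DHS}, every closed mean convex hypersurface has arbitrarily $C^2$-small perturbations whose flows have only spherical and nondegenerate cylindrical singularities. The latter are of Type I by Sun--Xue \cite{SX}. Now apply (i).

(iii)--(v) By monotonicity, the entropy of a blowup shrinker at $x_0$ is at most the Gaussian density at $(x_0,T)$. Limits of smooth flows contain no triple junctions \cite{W09}. Hence, if the cross-section of a blowup shrinker is one-dimensional and has entropy less than $2$, it is a smooth connected embedded shrinking curve of multiplicity one. Such a curve is planar by its ODE, and it is a line or the round circle by \cite{AL}. For $n=2$ this verifies the assumption of Theorem \ref{cb}, so that also $Z=\emptyset$. For $n=3$ it gives $Z=\emptyset$ under the assumption of (iv).

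In case (v), a blowup shrinker that splits off two lines has as cross-section a two-dimensional shrinker in $\R^3$ of entropy less than $4/e<3/2$. A stationary integral two-dimensional cone of density less than $3/2$ has a smooth link and is a plane. So the cross-section is smooth and embedded, by Allard's theorem. By Bernstein--Wang \cite{BW}, every nonflat smooth embedded shrinker in $\R^3$ has entropy at least $4/e$. Hence the cross-section is a plane, and $Z=\emptyset$.
\end{proof}

\noindent The proof of (i) shows that the flows in Theorem \ref{known}(ii) satisfy the assumption of Theorem \ref{cb}. So do two-convex flows, whose singularities are spheres and necks. For surfaces in $\R^3$, all blowup shrinkers are smooth, embedded and of multiplicity one by \cite{BK}, so those that split off a line are planes or round cylinders. This recovers all of Theorem \ref{known}.

\begin{proof}[Proof of Theorem \ref{counter}]
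We normalize the singular time to be $0$. Let $u$ be given by Proposition \ref{approx}, and put
\[
e=\cN[u],\qquad\nu=-\nabla u/|\nabla u| .
\]

\noindent\emph{Step 1: the hypersurfaces.} By \eqref{u0}, $u+|y|^2/2m\in\cO(\eps)$. Therefore $u$ extends smoothly across $\{x=0,\ y\neq0\}$, with $u(0,y)=-|y|^2/2m$, and continuously to the origin. By Lemma \ref{error}, $\nabla u\neq0$ in a punctured neighborhood of the origin. By \eqref{close},
\begin{equation}\label{hess}
\nabla^2u=\operatorname{diag}\big(0,-D^2B(y/\eps)\big)+o(1)\qquad\text{as } x\to0 .
\end{equation}
Since $u$ is radial and $u(x,0)=-f(x)$, it follows that $u$ is strictly concave in $y$ and
\begin{equation}\label{size}
f+c|y|^2\leq-u\leq f+C|y|^2 .
\end{equation}
So, for small $t<0$, the level set $M_t=\{u=t\}$ is a smooth closed hypersurface, and $M_t$ shrinks to the origin as $t\to0$. Its projection to $\R^k$ is
\[
D_t=\{f\leq|t|\}=\{d\leq\sigma\},\qquad\sigma=\frac1{\log(1/|t|)} .
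\]
The fibers of this projection are round $m$-spheres over the interior of $D_t$ and points over its boundary. The set $D_t$ is the preimage of a solid ellipsoid under $\zeta$, so it is a closed ball. Hence $M_t$ is an $n$-sphere. In the Euclidean metric, its inward speed and its mean curvature are
\[
V=\frac1{|\nabla u|},\qquad H=\frac{1-e}{|\nabla u|}.
\]

\noindent\emph{Step 2: the metric.} We have $\nu\otimes\nu\in\cO(1)$. So the tensor $e\,\nu\otimes\nu$ lies in $\cO(\eps\varrho^j)$ for every $j$. Taking $j\geq|\beta|$, we see that each derivative $\partial_x^\alpha\partial_y^\beta$ of this tensor tends to zero as $x\to0$, uniformly in $y$. It therefore extends to a smooth tensor near the origin, vanishing to infinite order along $\{x=0\}$. With a cutoff function $\chi$ on $\R^{n+1}$ as before, define
\[
g=g_{\mathrm{Eucl}}-\chi\big((x,y)/a\big)\,e\,\nu\otimes\nu .
\]
Because the tensor vanishes to infinite order at the origin, $g\to g_{\mathrm{Eucl}}$ in $C^\infty$ as $a\to0$. Fix a small $a$, and consider only times for which $M_t\subset B(0,a/2)$.

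The two metrics induce the same metric on $M_t$, and the $g$-unit normal is $\nu_g=(1-e)^{-1/2}\nu$. The restriction of the Lie derivative $\mathrm{Lie}_\nu(e\,\nu\otimes\nu)$ to $TM_t$ vanishes, since each of its terms retains a factor $\nu$. Hence
\[
A_g=\tfrac12\,\mathrm{Lie}_{\nu_g}g\big|_{TM_t}=(1-e)^{-1/2}A .
\]
The speed measured in $g$ is $V_g=(1-e)^{1/2}V$. Thus
\[
H_g=\frac{(1-e)^{1/2}}{|\nabla u|}=V_g>0 .
\]
So $\{M_t\}$ is an exact mean convex mean curvature flow in $(\R^{n+1},g)$.

\medskip\noindent\emph{Step 3: curvature and tangent flow.} We have $|\nabla u|A=-\nabla^2u|_{TM_t}$. Each tangent space meets $\{0\}\times\R^{m+1}$ in a subspace of dimension at least $m$. By \eqref{hess} and $D^2B\geq cI$, all eigenvalues of $|\nabla u|A$ are at least $-o(1)$, and the $m$ largest are at least $c-o(1)$. Since $|\nabla u|H\to1$ and $n=k+m$, this proves (i) for $t$ near $0$.

As $\lambda\to0$, the functions $\lambda^{-2}u(\lambda x,\lambda y)$ converge to $-|y|^2/2m$, locally uniformly, and smoothly on compact subsets of $\{y\neq0\}$. Indeed, $u+|y|^2/2m\in\cO(\eps)$, and $\eps$ vanishes to infinite order at $0$. Together with \eqref{size}, this proves (ii). At the points of $M_t$ with $y=0$, the mean curvature is comparable to $1/\eps\geq|t|^{-3/4}$, so the singularity is of Type II.

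\medskip\noindent\emph{Step 4: the diameter.} The point $x_*=\sigma\xi(\sigma^{-2})$ satisfies $d(x_*)=\sigma$, so $(x_*,0)\in M_t$. Take any path in $M_t$ from this point to a point with $x=0$. Its projection is a path in $D_t$, and is not longer, since the induced metric on $M_t$ is the Euclidean one. Follow the projected path until $|x|$ first equals $3\sigma/4$. Along this part, \eqref{spiral} gives
\[
\big\langle x,\xi(|x|^{-2})\big\rangle^2\geq\frac{4|x|^2-\sigma^2}3\geq\frac{20}{27}|x|^2 .
\]
Hence $|(x_1,x_2)|\geq\sigma/2$, and a continuous choice of the polar angle of $(x_1,x_2)$ stays within $\pi/4$ of $|x|^{-2}$. The quantity $|x|^{-2}$ increases by $7/(9\sigma^2)$ between the two ends. For small $\sigma$, the length of the path is therefore at least
\[
\frac\sigma2\Big(\frac7{9\sigma^2}-\frac\pi4\Big)\geq\frac1{3\sigma}=\frac13\log\frac1{|t|}.
\]
Starting the flow sufficiently close to time $0$ and translating time, we obtain (iii).
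\end{proof}

\end{document}
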